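\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\tO}{\tilde O}
\newcommand{\nl}{O(N^{-\infty})}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{A hyperbolic strange attractor of the KPP-Fisher delayed equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent The planar fronts of the delayed KPP-Fisher (diffusive Hutchinson) equation
$$u_t(t,x)=\Delta u(t,x)+u(t,x)(1-u(t-h,x)),\quad u\ge0, \eqno(*)$$
are known to be monotone or slowly oscillating, whereas simulations of the equation show complicated behavior. We prove that $(*)$ is chaotic for every sufficiently large delay. In a convex planar domain close to a disc, with Neumann conditions, it has a uniformly hyperbolic Smale-Williams attractor. On an interval, it has a hyperbolic horseshoe. Both results come from an asymptotic formula for the population that survives the passage of a fast front. This formula reduces the return map of $(*)$ to an explicit finite-dimensional map. The proofs do not use a computer.
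\end{abstract}

\section{Introduction and main results}

The equation
\begin{equation}\label{kpp}
u_t(t,x)=\Delta u(t,x)+u(t,x)(1-u(t-h,x)),\quad u\ge0,\ x\in\R^m,
\end{equation}
joins two classical models of population growth, and neither of them is chaotic. For $h=0$ it is the KPP-Fisher equation, whose positive solutions in a bounded habitat with no-flux conditions tend to $1$. Without diffusion it is Hutchinson's equation
\begin{equation}\label{hut}
U'(t)=U(t)(1-U(t-h)),
\end{equation}
which obeys a Poincar\'e-Bendixson theorem \cite{MS}. The equilibrium $1$ attracts all positive solutions of (\ref{hut}) if $h\le\pi/2$ \cite{BJ}, and there is a unique slowly oscillating cycle if $h>\pi/2$ \cite{J}.

Much of the work on (\ref{kpp}) concerns its planar waves $u=\phi(\nu\cdot x+ct)$, $|\nu|=1$. Their study began with \cite{ABBG,WZ}. Gomez and Trofimchuk \cite{GT}, and Kwong and Ou \cite{KO}, found all pairs $(h,c)$ for which a monotone front exists. In particular, there is none for $h>0.5607\dots$ For larger delays one considers semi-wavefronts, that is, positive bounded waves with $\phi(-\infty)=0$. Hasik and Trofimchuk \cite{HT} and Solar and Trofimchuk \cite{ST} proved the following (see also \cite{DN}).

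\begin{prop}
For all $h\ge0$ and $c\ge2$, Eq.~(\ref{kpp}) has a semi-wavefront of speed $c$, unique up to translation. Its profile is either monotone or slowly oscillating around $1$.
\end{prop}

The profile equation is again covered by the Poincar\'e-Bendixson theory, so these waves carry no chaos. This leaves open what the population does after the invasion has passed. Irregular wakes are familiar from simulations of oscillatory ecological models \cite{SLF}. For (\ref{kpp}), complicated spatially inhomogeneous regimes were observed numerically in \cite{AGK,AGK2}; see \cite{GKR} for the numerical study of such ``diffusion chaos''.

The rigorous results in bounded domains concern boundedness \cite{Lu}, convergence for small delays \cite{Fr}, and the birth and loss of stability of periodic solutions \cite{Mo,Yo}. For large delays, relaxation cycles were constructed for (\ref{hut}) and for two-patch models \cite{GK,KR}. Chaos has been proved for other equations, for instance \cite{TZ,WZg} and recently \cite{MG}. To our knowledge it has not been proved for (\ref{kpp}) in any domain. We show that it occurs for all large $h$, and that it can be attracting and uniformly hyperbolic.

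Let $\Omega\subset\R^m$ be a bounded convex domain with smooth boundary. After rescaling $x$, Eq.~(\ref{kpp}) in $L\Omega$ with no-flux conditions becomes
\begin{equation}\label{eq}
u_t=d\Delta u+u(1-u(t-h,x))\ \text{ in }\Omega,\qquad \partial_nu=0\ \text{ on }\partial\Omega,\qquad d=L^{-2}.
\end{equation}
We write $\av f$ for the mean of $f$ over $\Omega$, and $\|\cdot\|$ for supremum norms. Let $\lambda_1$ be the first positive Neumann eigenvalue of $-\Delta$, let $V$ be its eigenspace, and let $\Pi$ be the orthogonal projection onto $V$. Put
\begin{equation}\label{par}
N=e^h,\qquad s=dN,\qquad E=sN/4,\qquad \rho=e^{\lambda_1s/2}E^{-1/2}.
\end{equation}
For large $h$, the solutions we consider consist of short outbreaks separated by long periods of low density. We place a cross-section in the middle of such a period. Let
$$Z=\{\zeta\in C([-h,0]\times\bar\Omega):\av{\zeta(0,\cdot)}=0\},\qquad\Sigma=\{\zeta\in Z:\|\zeta\|<1/2\},$$
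and identify $\zeta\in\Sigma$ with the initial function $e^{-N/2+\theta}(1+\zeta(\theta,x))$, $\theta\in[-h,0]$. Let $P$ be the first return map of (\ref{eq}) to $\Sigma$. A compact invariant set of $P$ is \emph{hyperbolic} if over it $Z$ splits continuously into two invariant subbundles, one uniformly expanded and the other uniformly contracted by $DP$.

Our main results are the following.

\begin{thm}\label{A}
There is a strictly convex planar domain $\Omega$ with analytic boundary, as close to a disc as we wish, with the following property. For every sufficiently large $h$ there is an interval of sizes $L\sim(2/h)^{1/2}e^{h/2}$ for which $P$ is $C^1$ on an open set $\mathcal U\subset\Sigma$, $P(\mathcal U)\subset\mathcal U$, and $\mathcal U$ contains a compact invariant set $\mathcal A$ such that:
\begin{enumerate}
\item $\mathcal A$ is hyperbolic, with one unstable direction;
\item $P|_{\mathcal A}$ is conjugate to the shift on the solenoid
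$$\{(\vartheta_n)_{n\in\mathbb Z}:\ \vartheta_n\in\R/2\pi\mathbb Z,\ \vartheta_{n+1}=-2\vartheta_n\},$$
so it is mixing and has topological entropy $\ln2$;
\item every orbit in $\mathcal U$ is exponentially asymptotic to an orbit in $\mathcal A$, and a residual subset of $\mathcal U$ has the whole of $\mathcal A$ as its $\omega$-limit set.
\end{enumerate}
The initial functions whose solutions enter $\mathcal U$ form an open subset of the phase space $C([-h,0]\times\bar\Omega)$.
\end{thm}

\begin{thm}\label{B}
Let $\Omega=(0,\pi)$ and $\mu\ge10$. Let $s>1$ solve $(1+hs)e^{-s}=\mu$, so that $L\sim e^{h/2}(\ln h)^{-1/2}$. If $h$ is large enough (locally uniformly in $\mu$), then $P$ has a hyperbolic set on which it is conjugate to the shift on $\{-1,1\}^{\mathbb Z}$. The sequence $(\sigma_n)$ corresponds to a positive bounded entire solution with
$$\operatorname{sign}\big(u(\tau_n,0)-u(\tau_n,\pi)\big)=\sigma_n$$
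at its successive crossing times $\tau_n$ of $\Sigma$.
\end{thm}

Thus the end of the interval at which each outbreak comes first can be prescribed arbitrarily. By even reflection, Theorem \ref{B} gives chaotic, spatially periodic solutions of (\ref{kpp}) in every $\R^m$.

Theorem \ref{A} rests on a reduction which holds in any smooth convex domain.

\begin{thm}\label{C}
Fix $\mu,R>0$, and let $s$ be the larger root of $e^{-\lambda_1s}\sqrt E=\mu$. Define
$$F_\mu:V\to V,\qquad F_\mu(\beta)=\mu\,\Pi e^{|\nabla\beta|^2}\big/\av{e^{|\nabla\beta|^2}},$$
and regard elements of $V$ as elements of $Z$ independent of $\theta$. Then, as $h\to\infty$,
$$\rho^{-1}P(\rho\psi)-F_\mu(\Pi\psi(0,\cdot))\to0\quad\text{in }C^1(\{\|\psi\|\le R\},Z),$$
locally uniformly in $\mu$.
\end{thm}

\begin{rem}
The mechanism is a property of fast fronts. During an outbreak, $u(t,x)\approx U(t+v(x))$, where $v$ is small and $U$ solves (\ref{hut}). This is a front which crosses the habitat with local speed $L/|\nabla v|$. One delay later the population collapses, and we show that the density of the survivors is proportional to $e^{E|\nabla v|^2}$. So the population survives best where the front was slowest, and the next outbreak comes from that side. In a slightly triangular domain, this rule is an expanding map of degree $-2$ for the direction of the front.
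\end{rem}

\begin{rem}
We do not estimate how large $h$ must be, and we prove nothing for $h$ close to $\pi/2$. The horseshoe of Theorem \ref{B} is not attracting. Attracting chaos on an interval, and chaos in the wake of a front on the whole line, are not established here.
\end{rem}

Reducing a delay equation with a large parameter to a finite-dimensional map is a standard idea in the theory of relaxation oscillations, cf.\ \cite{GK,KR}. The new points are the survival formula (Lemma \ref{surv}) and the expanding map (Lemma \ref{exp}).

The paper is organized as follows. Section 2 describes the homogeneous solution. In Section 3 we compute the return map and prove Theorem \ref{C}. Section 4 contains a persistence lemma, and Section 5 constructs the domain. Theorems \ref{A} and \ref{B} are proved in Sections 6 and 7.

\section{The homogeneous solution}

We write $\tO(\alpha)$ for a quantity bounded by $Ch^C\alpha$, and $\nl$ for a quantity which is $O(N^{-k})$ for every $k$. The constants do not depend on $h$. We also write $f_h(t)=f(t-h)$. Set
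$$t_0=-N/2,\qquad t_-=-h^2,\qquad t_1=h+2\ln h,\qquad t_2=t_1+h.$$
Let $U$ solve (\ref{hut}) with $U(t)=e^t$ on $[t_0-h,t_0]$. Put $I(t)=\int_{t_0-h}^tU$ and $T=I(t_1)$.

\begin{lem}\label{hom}
We have $0<U(t)\le e^t$, and
\begin{gather*}
U(t)=e^{t-e^{t-h}}(1+\tO(N^{-1}))\ \text{ for }t\le t_1,\qquad U(t)-I(t)=\tO(N^{-1})\ \text{ for }t\le2\ln h,\\
T=N+\tO(1),\qquad \int_{2\ln h}^{t_1}U^2=N^2/4+\tO(N),\qquad U(t_2)=e^{t_2-T}.
\end{gather*}
In particular, $U\le N$ for $t\le t_1$, $U_h\le h^2$ for $t\le t_1$, and $U(t_1)=\nl$.
\end{lem}

\begin{proof}
For $t\ge t_0$ we have $U(t)=\exp(t-I(t-h))$, so $U\le e^t$ and $I\le e^t$. If $t\le2\ln h$, then $I(t-h)\le h^2/N$. Hence $U(t)=e^t(1+\tO(N^{-1}))$ and $I(t)=e^t+\tO(N^{-1})$ for these $t$. Inserting this in the formula for $U$ gives the first expansion. The integrals follow from the substitution $x=e^{t-h}$, since $\int_0^\infty e^{-x}dx=1$ and $\int_0^\infty xe^{-2x}dx=1/4$.
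\end{proof}

For $t\ge t_--2h$, define
$$a=U'/U=1-U_h,\qquad b=\frac{U''-U'}{2U}=\frac{a'+a^2-a}2,\qquad k=h(2U_h-I_h).$$
The functions $a,b$ are the Taylor coefficients in $v$ of $U(t+\ln(1+v))/U(t)$. Direct differentiation gives
\begin{equation}\label{ab}
a'=-U_ha_h,\qquad b'=-U_h(b_h+aa_h),\qquad k'+U_h(k_h-ha_h)=hU_h(U-I)_{2h}.
\end{equation}
By Lemma \ref{hom}, $a,b,k=\tO(1)$ for $t\le t_1$, and $a-1,b,k=\nl$ for $t\le t_-$.

\section{The return map}

Throughout this section $R$ is fixed, $h$ is large, and
\begin{equation}\label{st}
1\le s\le h^2,\qquad\rho\le N^{-1/5}.
\end{equation}
In particular, $d=\tO(N^{-1})$ and $E\ge N/4$. The Neumann heat semigroup $e^{\sigma\Delta}$ is a bounded analytic semigroup of contractions of $C(\bar\Omega)$. If $\av f=0$ and $\sigma\ge1/4$, then for each $l$
\begin{equation}\label{heat}
\|e^{\sigma\Delta}f\|_{C^l}\le C_le^{-\lambda_1\sigma}\|f\|,\qquad
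\|e^{\lambda_1\sigma}e^{\sigma\Delta}f-\Pi f\|_{C^l}=o(1)\|f\|\ \text{ as }\sigma\to\infty.
\end{equation}

We start (\ref{eq}) at time $t_0$ and allow $\zeta$ to be complex, so that derivatives can be estimated by Cauchy's inequalities. By the method of steps, the solution exists for all $t\ge t_0$ and is holomorphic in $\zeta$. The ratio $\chi=u/U$ satisfies
\begin{equation}\label{chi}
\chi_t=d\Delta\chi-U_h(\chi_h-1)\chi,\qquad\chi(t_0+\theta)=1+\zeta(\theta).
\end{equation}
Set
$$S=e^{s\Delta/2},\qquad v=S\zeta(0,\cdot),\qquad w=w(\zeta)=\chi(t_2,\cdot).$$
Note that $w(0)=1$. Below, the dot denotes the bilinear scalar product.

\begin{lem}\label{surv}
For complex $\zeta$ with $\|\zeta\|\le2R\rho$,
\begin{equation}\label{w}
w=\exp(E\,\nabla v\cdot\nabla v)+\tO(N^{-1/2})\quad\text{uniformly on }\bar\Omega.
\end{equation}
Moreover, $\chi=1+o(1)$ for $t\le t_1$, and $u=\nl$ for $t\in[t_1,t_2]$.
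\end{lem}

\begin{proof}
By (\ref{heat}), $\|v\|_{C^2}\le CE^{-1/2}\le CN^{-1/2}$. Put $\tilde\chi=1+av+bv^2$ and $\epsilon=\chi-\tilde\chi$. Observe that $\partial_n\tilde\chi=0$.

\underline{Step I: before the outbreak.} Since $\int_{t_0}^{t_-}U_h\le e^{-h^2}$, Duhamel's formula gives
$$\chi(t)=1+e^{(s/2+td)\Delta}\zeta(0)+\nl,\qquad t_0\le t\le t_-.$$
Hence $\epsilon=\tO(N^{-3/2})$ on $[t_--h,t_-]$, by (\ref{heat}).

\underline{Step II: the outbreak.} By (\ref{ab}),
$$\tilde\chi_t-d\Delta\tilde\chi+U_h(\tilde\chi_h-1)\tilde\chi=-d\Delta\tilde\chi+U_h\big[(a_hb+ab_h)v^3+bb_hv^4\big].$$
The right side is $\tO(N^{-3/2})$ on $[t_-,t_1]$. Therefore
$$\epsilon_t=d\Delta\epsilon-U_h\big[(\chi_h-1)\epsilon+\tilde\chi\epsilon_h\big]+\tO(N^{-3/2}).$$
As $\int_{t_-}^hU_h\le1$, Gronwall's inequality gives $\epsilon=\tO(N^{-3/2})$ on $[t_-,h]$. It applies as long as $\|\chi\|\le2$, and the resulting bound keeps this true. On $[h,t_1]$ the delayed terms are already estimated: $U_h(\chi_h-1)=\tO(N^{-1/2})$ and $U_h\epsilon_h=\tO(N^{-3/2})$. Thus
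\begin{equation}\label{out}
\chi=1+av+bv^2+\tO(N^{-3/2}),\qquad t_-\le t\le t_1.
\end{equation}
It follows that $\operatorname{Re}u_h>0$ on $[t_1,t_2]$. Hence $\|u(t)\|\le e^h\|u(t_1)\|=\nl$ there.

\underline{Step III: the collapse.} On $[t_1,t_2]$ define
$$G(t,x)=U_hv+\tfrac12(U_h'-U_h)v^2=U_h\big(v-\tfrac12U_{2h}v^2\big).$$
Then $G_t=U_h(a_hv+b_hv^2)$ and $\partial_nG=0$. Since $U_h\le N$, (\ref{out}) yields
$$W:=U_h(\chi_h-1)=G_t+\tO(N^{-1/2}).$$
Let $X_\sigma$ be the reflecting Brownian motion in $\bar\Omega$ with generator $d\Delta$, started at $x$ and driven by a standard Brownian motion $\mathcal B$. The Feynman-Kac formula \cite{Fre} for (\ref{chi}) reads
$$w(x)=\mathbb E\Big[\chi(t_1,X_h)\exp\Big(-\int_0^hW(t_2-\sigma,X_\sigma)\,d\sigma\Big)\Big].$$
In the integrals below, $G$ and its derivatives are evaluated at $(t_2-\sigma,X_\sigma)$. It\^o's formula has no boundary term because $\partial_nG=0$, and it gives
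$$-\int_0^hG_t\,d\sigma=G(t_1,X_h)-G(t_2,x)-d\int_0^h\Delta G\,d\sigma-M,\qquad M=\sqrt{2d}\int_0^h\nabla G\cdot d\mathcal B.$$
By Lemma \ref{hom}, the first three terms on the right are $\tO(N^{-1/2})$. The same is true of $\chi(t_1)-1$. Hence
$$w(x)=\mathbb E\big[e^{-M}(1+\tO(N^{-1/2}))\big].$$

Now $\nabla G=U_h\nabla v\,(1+\tO(N^{-1/2}))$ and $d\int_{t_1}^{t_2}U_h^2=E(1+\tO(N^{-1}))$. So $d\int_0^h|\nabla G|^2d\sigma\le C$ on every path. Consequently, with $Q=d\int_0^h\nabla G\cdot\nabla G\,d\sigma$,
$$|Q|\le C,\qquad\mathbb E|e^{-M}|^2\le C,\qquad\mathbb E\,e^{-M-Q}=1.$$
Since $\Omega$ is convex, $\mathbb E|X_\sigma-x|^2\le2md\sigma=\tO(N^{-1})$. The function $E\,\nabla v\cdot\nabla v$ has a bounded Lipschitz constant. Therefore
$$Q=E\,\nabla v(x)\cdot\nabla v(x)+\tO(N^{-1/2})\quad\text{in mean square}.$$
Writing $e^{-M}=e^{-M-Q}e^Q$ and using the Cauchy-Schwarz inequality, we obtain (\ref{w}).
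\end{proof}

\begin{lem}\label{ret}
For real $\zeta$ with $\|\zeta\|\le R\rho$, the map $P$ is defined and $C^1$, and
$$P(\zeta)=S\big(w/\av w-1\big)+\mathcal R(\zeta),$$
where
$$\|\mathcal R\|\le\tO(N^{-1})\|w-1\|+\nl,\qquad\|D\mathcal R\|\le\tO(N^{-1})\|Dw\|+\nl.$$
A complete orbit of $P$ in this ball is determined by any one of its points.
\end{lem}

\begin{proof}
First let $\zeta$ be complex, with $\|\zeta\|\le2R\rho$. The function $y=e^{T-t}u$ satisfies
$$y_t=d\Delta y-u_hy,\qquad y(t_2)=w.$$
As long as $y$ stays bounded and $t\le3N/4$, we have $u_h=\nl$. This follows from Lemma \ref{surv} and from $e^{t-T}\le e^{-N/5}$. By Duhamel's formula,
$$y_*(t):=y(t)-e^{(t-t_2)d\Delta}w=\nl,\qquad t_2\le t\le3N/4.$$

We next use the time regularity estimates for analytic semigroups \cite[Chapter 4]{Lun}. Their constants do not depend on $d$, because $\|td\Delta e^{td\Delta}\|\le C$. They show first that $y$ is uniformly H\"older in $t$ on $[N/5,3N/4]$. The forcing term $e^{t-h-T}y_hy$ then has H\"older norm $\nl$, and so $\partial_ty_*=\nl$ on $[N/4,3N/4]$. By Cauchy's inequalities, $y_*$ is $\nl$ in $C^1$ jointly in $t$ and $\zeta$, for $\|\zeta\|\le R\rho$.

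For real $\zeta$ we have $1/2\le w\le C$. The implicit function theorem gives a unique time $\tau\in[N/4,3N/4]$ with $\av{u(\tau)}=e^{t_0}$, and
\begin{equation}\label{tau}
\tau=T+t_0-\ln\av w+\nl\quad\text{in }C^1.
\end{equation}
The state at this time is
$$P(\zeta)(\theta)=\frac{y(\tau+\theta)}{\av{y(\tau)}}-1=e^{(\tau+\theta-t_2)d\Delta}\big(w/\av w-1\big)+\nl\quad\text{in }C^1.$$
Here $(\tau+\theta-t_2)d=s/2+\tO(N^{-1})$. Together with (\ref{heat}) and (\ref{tau}), this gives the bounds on $\mathcal R$. Also $P(\zeta)\in\Sigma$: by (\ref{heat}) this is clear when $s\to\infty$, which holds in all our applications. (For bounded $s$, read $P$ as the map to the hyperplane $Z$ just constructed.)

There is no earlier return to $\Sigma$. Indeed, $\av u$ increases strictly on $[t_0,t_0+2]$ and on $[t_2,\tau]$, while $u_h>\frac32e^{t_0-h}$ on $[t_0+2,t_2]$.

Finally, a complete orbit gives a positive entire classical solution. The identity $u_h=1-(u_t-d\Delta u)/u$ recovers its whole past from one state, and hence also its earlier crossings of $\Sigma$.
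\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Here $s\sim h/(2\lambda_1)$ and $\rho=\mu^{-1/2}E^{-1/4}$, so (\ref{st}) holds. Let $\zeta=\rho\psi$ and $\beta=\Pi\psi(0)$. By (\ref{heat}),
$$\sqrt E\,v=e^{\lambda_1s/2}S\psi(0)=\beta+o(1)\quad\text{in }C^1(\bar\Omega).$$
By Lemma \ref{surv}, $w-e^{\nabla\beta\cdot\nabla\beta}\to0$ uniformly on the complex ball $\|\psi\|\le2R$. Hence this difference tends to zero in $C^1$ on the real ball $\|\psi\|\le R$. On functions of mean zero,
$$\rho^{-1}S=\mu e^{\lambda_1s/2}S=\mu\Pi+o(1).$$
Since $\rho^{-1}\mathcal R(\rho\psi)=\tO(N^{-1/2})$ in $C^1$, the theorem follows from Lemma \ref{ret}.
\end{proof}

On the interval we also need the linear part of $w$, which is hidden in the error term of (\ref{w}).

\begin{lem}\label{lin}
$Dw(0)\zeta=v-hs\,\Delta v+\tO(N^{-1})\|\zeta\|$.
\end{lem}

\begin{proof}
Let $\|\zeta\|=1$. The derivative $\xi$ of $\chi$ in the direction $\zeta$ solves $\xi_t=d\Delta\xi-U_h\xi_h$. Put
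$$\bar v(t)=e^{(s/2+td)\Delta}\zeta(0),\qquad\tilde\xi=a\bar v+kd\Delta\bar v.$$
As in Step I above, $\xi-\tilde\xi=\nl$ on $[t_--h,t_-]$. On $[t_-,t_2]$ we have $a_h,k_h=\tO(1)$, and
$$\bar v_h=\bar v-hd\Delta\bar v+\tO(N^{-2}),\qquad d\Delta\bar v_h=d\Delta\bar v+\tO(N^{-2}).$$
By (\ref{ab}) and Lemma \ref{hom},
$$\tilde\xi_t-d\Delta\tilde\xi+U_h\tilde\xi_h=hU_h(U-I)_{2h}\,d\Delta\bar v+U_h\tO(N^{-2})=U_h\tO(N^{-2}).$$
As in Step II, this gives $\xi-\tilde\xi=\tO(N^{-2})$ up to time $t_1$. One more step of length $h$, with $U_h\le N$, gives $\xi-\tilde\xi=\tO(N^{-1})$ at $t_2$. It remains to note that $a(t_2)=1+\nl$, that $k(t_2)=-hN+\tO(1)$, and that $\bar v(t_2)=v+\tO(N^{-1})$ in $C^2$.
\end{proof}

\section{Persistence of expanding dynamics}

The next lemma is a form of the usual shadowing argument. We include the proof because the maps are not invertible and the phase space depends on $h$.

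Let $\mathcal M$ be a circle, or $\R^2$ with the maximum norm. Let $F:\mathcal M\to\mathcal M$ be smooth, and let $K\subset\mathcal M$ be a compact set on which $\|DF^{-1}\|<1$. Denote by $\hat K$ the space of complete $F$-orbits in $K$, with the product topology. Let $B$ be a closed ball of a Banach space. Let $\Gamma:\mathcal M\to B$ be $C^1$, with bounded derivative and with values at distance at least $1$ from $\partial B$. Consider a map
$$\mathcal P(\xi,\eta)=\big(F(\xi)+f_1(\xi,\eta),\ \Gamma(\xi)+f_2(\xi,\eta)\big),\qquad\|f_i\|_{C^1}\le\varepsilon,$$
defined for $\operatorname{dist}(\xi,K)\le1$ and $\eta\in B$.

\begin{lem}\label{per}
Suppose that $\varepsilon$ is smaller than a constant depending only on $F$, $K$ and $\sup\|D\Gamma\|$.
\begin{enumerate}
\item To each $(\hat\xi_n)\in\hat K$ there corresponds a complete $\mathcal P$-orbit $(\xi_n,\eta_n)$ with $|\xi_n-\hat\xi_n|\le C\varepsilon$. The correspondence is continuous, injective, and commutes with the shift. On the compact union $\mathcal A$ of these orbits, $D\mathcal P$ has a hyperbolic splitting along each orbit, with uniform constants and $\dim\mathcal M$ unstable directions.
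\item If $K=\mathcal M$ is a circle, then every forward orbit is exponentially asymptotic to an orbit in $\mathcal A$. A residual set of points has $\omega$-limit set $\mathcal A$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\kappa\in(1/2,1)$ and a small $r_0>0$ with the following property. For every $\xi\in K$, the map $F$ is injective on the $2r_0$-ball about $\xi$, and its local inverse is defined and $\kappa$-Lipschitz on the $2r_0$-ball about $F(\xi)$. Use the norm $\max(|\xi|,\varkappa\|\eta\|)$, where $\varkappa>0$ and $\varkappa\sup\|D\Gamma\|\le1/2$.

1. Let $\gamma_n$ be the inverse branch taking $\hat\xi_{n+1}$ to $\hat\xi_n$. On sequences with $|\xi_n-\hat\xi_n|\le r_0$ and $\eta_n\in B$, the orbit equations are equivalent to
\begin{equation}\label{fp}
\xi_n=\gamma_n\big(\xi_{n+1}-f_1(\xi_n,\eta_n)\big),\qquad\eta_n=\Gamma(\xi_{n-1})+f_2(\xi_{n-1},\eta_{n-1}).
\end{equation}
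The right side maps this set of sequences into itself. It is a contraction in the supremum norm, with constant $\kappa'=\kappa+C\varepsilon<1$. Its fixed point satisfies $|\xi_n-\hat\xi_n|\le C\varepsilon$, and uniqueness gives commutation with the shift. Each coordinate of each successive approximation depends continuously on finitely many $\hat\xi_n$. This gives continuity. Two $F$-orbits in $K$ which stay $r_0$-close coincide, because the $\gamma_n$ contract. This gives injectivity.

If $D\mathcal P$ takes $(\xi',\eta')$ to $(\xi'',\eta'')$, then
$$|\xi'|\le\kappa|\xi''|+C\varepsilon|(\xi',\eta')|,\qquad\varkappa\|\eta''\|\le(\tfrac12+C\varepsilon)|(\xi',\eta')|.$$
So the cone $\varkappa\|\eta'\|\le|\xi'|$ is strictly invariant and uniformly expanded. Vectors whose images lie outside this cone are uniformly contracted. This is the cone criterion for hyperbolicity.

2. The first component $(\xi_n)_{n\ge0}$ of a forward orbit is an $\varepsilon$-pseudo-orbit of $F$. Pulling back by inverse branches, we find a unique $F$-orbit $(\hat\xi_n)_{n\ge0}$ within $C\varepsilon$ of it. The point $H(\xi_0,\eta_0):=\hat\xi_0$ depends continuously on $(\xi_0,\eta_0)$. Extend $(\hat\xi_n)$ backwards, and let $D_n$ be the distance at time $n$ to the corresponding orbit in $\mathcal A$. The sequence $D_n$ is bounded, and (\ref{fp}) gives
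$$D_n\le\kappa'\max(D_{n-1},D_n,D_{n+1}),\qquad n\ge1.$$
Hence $D_n\le C\kappa'^{\,n}$.

The cone inequalities also hold for differences of nearby points. So $H$ is injective on each circle $\eta=\mathrm{const}$, and is therefore a homeomorphism of that circle onto $\mathcal M$. Thus $H$ is an open map. The points with dense $F$-orbit form a residual set, and so does their preimage under $H$. A dense forward orbit of $F$ lifts to a dense forward orbit in $\hat K$. This completes the proof.
\end{proof}

In our applications, Lemma \ref{ret} shows that an orbit is determined by one of its points. Then $\mathcal P|_{\mathcal A}$ is conjugate to the shift on $\hat K$, and $\mathcal A$ is a hyperbolic set.

\section{An expanding map of the circle}

In this section $z=x+iy=re^{i\alpha}$ is a point of the plane. Let $j=1.841\dots$ be the first zero of the derivative of the Bessel function $J_1$. For small $\delta>0$, consider the strictly convex domain
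$$r<j(1+\delta\cos3\alpha).$$
For $\delta=0$, the first positive Neumann eigenvalue is $1$, and the eigenfunctions are $J_1(r)e^{\pm i\alpha}$. This eigenvalue is simple in the class of functions with $\Phi(e^{2\pi i/3}z)=e^{2\pi i/3}\Phi(z)$. So it continues smoothly in $\delta$, together with an eigenfunction $\Phi=\varphi_1+i\varphi_2$ satisfying $\Phi(\bar z)=\overline{\Phi(z)}$; see \cite{He}. The eigenspace $V$ is spanned by $\varphi_1$ and $\varphi_2$.

We dilate the domain so that $\lambda_1=1$, and call the result $\Omega_\delta$. Near the origin, after normalization,
\begin{equation}\label{FB}
\Phi=2J_1(r)e^{i\alpha}+c_{-2}J_2(r)e^{-2i\alpha}+c_4J_4(r)e^{4i\alpha}+\cdots.
\end{equation}
The sum runs over the indices $n\equiv1\pmod3$. The coefficients are real, and the part after the first term is $O(\delta)$.

\begin{lem}\label{co}
We have $c_{-2}=\dot c_{-2}\delta+O(\delta^2)$ and $c_4=\dot c_4\delta+O(\delta^2)$, where $\dot c_{-2}>0$ and $\dot c_{-2}+\dot c_4>0$.
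\end{lem}

\begin{proof}
Let $\Phi_0=2J_1e^{i\alpha}$, and let $\dot\Phi$ be the $\delta$-derivative of the eigenfunction before the dilation. To first order, the Neumann condition is
$$\dot\Phi_r+j\cos3\alpha\,\partial_r^2\Phi_0+\frac3j\sin3\alpha\,\partial_\alpha\Phi_0=0\quad\text{at }r=j.$$
The change of the eigenvalue affects only the mode $e^{i\alpha}$. Put $\Lambda=j^2$. Since $jJ_1''(j)=-(\Lambda-1)J_1(j)/j$, we obtain
$$\dot c_{-2}J_2'(j)=(\Lambda+2)J_1(j)/j,\qquad\dot c_4J_4'(j)=(\Lambda-4)J_1(j)/j.$$
The Bessel recurrences and $J_1'(j)=0$ give
$$J_2'(j)=(1-2/\Lambda)J_1(j),\qquad J_4'(j)=(32/\Lambda-1-96/\Lambda^2)J_1(j).$$
As $3.389<\Lambda<3.393$, it follows that
$$j\dot c_{-2}=\frac{\Lambda(\Lambda+2)}{\Lambda-2}>13,\qquad j\dot c_4=\frac{\Lambda^2(\Lambda-4)}{32\Lambda-\Lambda^2-96}>-8.\qedhere$$
\end{proof}

For $\vartheta\in\R/2\pi\mathbb Z$, put $q_\vartheta=|\nabla\operatorname{Re}(e^{-i\vartheta}\Phi)|^2$.

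\begin{lem}\label{exp}
For small $\delta>0$, each $q_\vartheta$ attains its maximum over $\bar\Omega_\delta$ at a single point $z_\vartheta$. This maximum is interior and nondegenerate, and $\Phi(z_\vartheta)\ne0$. The map
$$g(\vartheta)=\arg\Phi(z_\vartheta)$$
has degree $-2$ and is expanding in a smooth metric on the circle.
\end{lem}

\begin{proof}
\underline{Step I: the leading order.} For $\delta=0$,
$$q_\vartheta=(2J_1')^2\cos^2(\alpha-\vartheta)+(2J_1/r)^2\sin^2(\alpha-\vartheta).$$
Both $|2J_1'|$ and $|2J_1/r|$ equal $1$ at $r=0$ and are smaller for $r>0$. By (\ref{FB}),
$$\Phi=z+\tfrac18c_{-2}\bar z^2-\tfrac18z|z|^2+O(|z|^4).$$
In the coordinates $X+iY=e^{-i\vartheta}z$, this gives
$$q_\vartheta=1+\tfrac12c_{-2}(X\cos3\vartheta-Y\sin3\vartheta)-\tfrac34X^2-\tfrac14Y^2+O(\delta^2|z|^2+|z|^3).$$
So the maximum is unique and nondegenerate for small $\delta$. Its position is smooth in $(\delta,\vartheta)$, and
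$$z_\vartheta=\tfrac13c_{-2}e^{i\vartheta}(\cos3\vartheta-3i\sin3\vartheta)+O(\delta^2).$$
Thus, as $\delta\to0$, the map $g$ converges with all derivatives to
$$g_0(\vartheta)=\vartheta+\arg(\cos3\vartheta-3i\sin3\vartheta),$$
which has degree $-2$. A direct computation gives
\begin{equation}\label{g0}
g_0'=-\frac{8\cos^23\vartheta}{1+8\sin^23\vartheta},\qquad\sin3g_0=-\frac{8\sin3\vartheta\cos^33\vartheta}{(1+8\sin^23\vartheta)^{3/2}}.
\end{equation}

The symmetries of $\Phi$ and the identity $q_{\vartheta+\pi}=q_\vartheta$ give
$$g(-\vartheta)=-g(\vartheta),\quad g(\vartheta+\pi/3)=g(\vartheta)+4\pi/3,\quad g(0)=0,\quad g(\pi/2)=\pi.$$
It therefore suffices to work on $[\pi/3,\pi/2]$. There $g_0$ has one critical point, $\pi/2$, so the next order is needed at this point.

\underline{Step II: $g'(\pi/2)<0$.} The function $\varphi_1$ is even in $y$, and $\varphi_2$ is odd. Hence $z_{\pi/2}=x_0$ is real, and $x_0=-c_{-2}+O(\delta^2)$. On the real axis $q_{\pi/2}=\varphi_{2,y}^2$, so $\varphi_{2,xy}(x_0)=0$. At $\vartheta=\pi/2$ we have $\partial_\vartheta q_\vartheta=-2\nabla\varphi_1\cdot\nabla\varphi_2$. Differentiate the relation $\partial_yq_\vartheta(z_\vartheta)=0$ in $\vartheta$, and write $\dot y$ for the derivative of $\operatorname{Im}z_\vartheta$. At $x_0$ we get
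$$(\partial_y^2q_{\pi/2})\,\dot y=2\varphi_{1,yy}\varphi_{2,y},\qquad\text{so}\qquad\dot y=-\tfrac43\varphi_{1,yy}(x_0)(1+o(1)).$$
Next, $2\partial_z(J_ne^{in\alpha})=J_{n-1}e^{i(n-1)\alpha}$ and $J_{-n}=(-1)^nJ_n$. Thus (\ref{FB}) yields
$$\varphi_{1,y}-\varphi_{2,x}=-2\operatorname{Im}\partial_z\Phi=-(c_{-2}+c_4)J_3(r)\sin3\alpha+O(\delta r^6).$$
Differentiate this in $y$ and use $\varphi_{2,xy}(x_0)=0$. The result is
$$\varphi_{1,yy}(x_0)=-\tfrac1{16}(c_{-2}+c_4)x_0^2\,(1+o(1)).$$
Therefore, by Lemma \ref{co},
$$g'(\pi/2)=\frac{\varphi_{2,y}(x_0)\,\dot y}{\varphi_1(x_0)}=-\frac{c_{-2}(c_{-2}+c_4)}{12}(1+o(1))=:-\eta<0.$$

\underline{Step III: expansion.} We use a singular metric, as is customary for postcritically finite maps. On $(\pi/3,\pi/2)$, let
$$\Xi=|g'|\,\Big|\frac{\sin3\vartheta}{\sin3g}\Big|^{2/3}.$$
By (\ref{g0}), the same expression for $g_0$ is identically $2$. The quotient $\sin3g/\sin3\vartheta$ is smooth at $\pi/3$. Hence $\Xi\to2$ as $\delta\to0$, uniformly on $(\pi/3,\pi/2-\tau_0]$ for each $\tau_0>0$.

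Now let $\vartheta=\pi/2-\tau$. The derivative $g'$ is even in $\tau$, and $g_0'=-8\tau^2+O(\tau^4)$. So, as $(\tau,\delta)\to0$,
$$|g'|=(\eta+8\tau^2)(1+o(1)),\qquad|\sin3g|=(3\eta\tau+8\tau^3)(1+o(1)).$$
The inequality of the means gives
$$(3\eta\tau+8\tau^3)^2=\tfrac1{32}(32\tau^2)(3\eta+8\tau^2)^2\le\tfrac14(\eta+8\tau^2)^3.$$
Thus $\Xi\ge4^{1/3}(1+o(1))$ near $\pi/2$. We conclude that, for small $\delta$, $g'<0$ everywhere and $\Xi\ge3/2$.

Fix such a $\delta$, and consider the smooth metric $(\sin^23\vartheta+\nu)^{-1/3}|d\vartheta|$ with $\nu>0$. Let $\Xi_\nu$ be the expansion factor of $g$ in this metric. It lies between $\Xi$ and $|g'|$. So it is at least $3/2$ near $\pi/3$, where $|g'|$ is close to $8$. On the rest of $[\pi/3,\pi/2]$, the function $|\sin3\vartheta|$ is bounded below, and $1/\Xi_\nu\to1/\Xi$ uniformly as $\nu\to0$. Hence $\Xi_\nu\ge1.4$ for small $\nu$.
\end{proof}

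\section{Proof of Theorem \ref{A}}

Fix $\delta$ as in Lemma \ref{exp}, and let $\Omega=\Omega_\delta$. By symmetry $\av{\Phi^2}=0$. So $\varphi_1$ and $\varphi_2$ are orthogonal and have the same mean square $\nu_0$. Write the nonzero elements of $V$ as
$$\beta=\frac\mu{\nu_0}e^l\operatorname{Re}(e^{-i\vartheta}\Phi),\qquad l\in\R.$$
In the coordinate $e^{l+i\vartheta}$, the map $F_\mu$ becomes
$$e^{l+i\vartheta}\mapsto\Psi(\lambda,\vartheta):=\frac{\av{\Phi e^{\lambda q_\vartheta}}}{\av{e^{\lambda q_\vartheta}}},\qquad\lambda=(\mu e^l/\nu_0)^2.$$
By the Morse lemma with parameters, there are coordinates $\omega$ near $z_\vartheta$, smooth in $\vartheta$, in which $q_\vartheta=\max q_\vartheta-|\omega|^2$. The rest of $\Omega$ contributes exponentially small terms. Laplace's method, after the substitution $\omega\to\lambda^{-1/2}\omega$, gives
$$\Psi\to\Phi(z_\vartheta),\qquad\partial_\vartheta\Psi\to\frac d{d\vartheta}\Phi(z_\vartheta),\qquad\lambda\partial_\lambda\Psi\to0$$
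as $\lambda\to\infty$, uniformly in $\vartheta$. Hence, as $\mu\to\infty$, the map $F_\mu$ converges in $C^1$, for $l$ in bounded sets, to
$$(\vartheta,l)\mapsto\big(g(\vartheta),\ln|\Phi(z_\vartheta)|\big).$$

Decompose $\psi=\beta+\psi'$, where $\beta=\Pi\psi(0)$. The norms of the two projections do not depend on $h$. Let $\xi$ be the arc length for the metric of Lemma \ref{exp}. Put
$$\eta=(l,\psi'),\qquad F=g,\qquad\Gamma=(\ln|\Phi(z_\vartheta)|,0),$$
and let $B$ be the ball of radius $1+\max\|\Gamma\|$ about the origin. Take $\varepsilon<1$ as in Lemma \ref{per}.

First choose $\mu_0$ so large that, for $\mu\ge\mu_0$, the error in the limit above is below $\varepsilon/2$. By Theorem \ref{C}, if $h$ is large and $\mu\in[\mu_0,2\mu_0]$, then $\mathcal P(\psi)=\rho^{-1}P(\rho\psi)$ satisfies the hypotheses of Lemma \ref{per} with $K=\mathcal M$. These values of $\mu$ give an interval of sizes $L=(N/s)^{1/2}$, where $s\sim h/2$.

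Let $\mathcal U$ correspond to $\mathcal M\times\operatorname{int}B$. Then $P(\mathcal U)\subset\mathcal U$. An expanding circle map of degree $-2$ is conjugate to $\vartheta\mapsto-2\vartheta$ \cite{Sh}. Assertions 1--3 now follow from Lemmas \ref{per} and \ref{ret}. Solutions cross $\Sigma$ transversally, because $\av u$ has a positive derivative there. The last assertion therefore follows from continuous dependence on the initial function. \qed

\begin{rem}
A localized invasion can lead to $\mathcal A$. Let $\phi\ge0$ be continuous, with $\av{\phi\Phi}\ne0$, and take the initial function $\varepsilon_0\phi$, where $\varepsilon_0\ll e^{-N/2}$. Until $\av u$ reaches $e^{-N/2}$, the delayed term is $\nl$. If this takes a time $t$ with $dt=s/2+O(1)$, then (\ref{heat}) shows that the solution meets $\Sigma$ at
$$\zeta=e^{-dt}\big(\Pi\phi/\av\phi+o(1)\big).$$
Since $\rho=e^{-s/2}/\mu$, for large $h$ this point lies in $\mathcal U$ for an interval of values of $\varepsilon_0$.
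\end{rem}

\section{Proof of Theorem \ref{B}}

On $(0,\pi)$ the map $F_\mu$ vanishes by symmetry. We therefore work on a smaller scale, at which the first two modes interact. Now $\lambda_1=1$ and $s=\ln h+\ln\ln h+O(1)$. Thus $\rho=\tO(N^{-1/2})$, and (\ref{st}) holds. Put
$$\rho_*=e^{3s}/E=\tO(N^{-1}),\qquad\zeta=\rho_*\psi,$$
where $\psi$ is complex and $\|\psi\|\le2R$.

\underline{Step I: the limit map.} The function $w-\exp(Ev_x^2)$ is holomorphic in $\zeta$, and it is $\tO(N^{-1/2})$ on the ball $\|\zeta\|\le\rho$. It vanishes at $0$, and its derivative there is $Dw(0)$. On the ball $\|\zeta\|\le2R\rho_*$ it therefore differs from $Dw(0)\zeta$ by
$$\tO(N^{-1/2})(\rho_*/\rho)^2=\tO(N^{-3/2}).$$
By Lemma \ref{lin},
$$w=1+v-hs\,v_{xx}+Ev_x^2+\tO(N^{-3/2}).$$
In particular, $w-1=\tO(N^{-1})$, and so $w/\av w-1=w-\av w+\tO(N^{-2})$.

Let $p$ and $q$ be the coefficients of $\cos x$ and $\cos2x$ in $\psi(0,\cdot)$. Since $hse^{-4s}\le\mu e^{-3s}$,
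$$\rho_*^{-1}S(v-hs\,v_{xx})=\mu p\cos x+O(e^{-3s}).$$
Furthermore,
$$\rho_*^{-2}v_x^2=e^{-s}p^2\sin^2x+4e^{-5s/2}pq\sin x\sin2x+O(e^{-4s}).$$
Using $E\rho_*=e^{3s}$, we find
$$\rho_*^{-1}S\big(Ev_x^2-E\av{v_x^2}\big)=2pq\cos x-\tfrac12p^2\cos2x+O(e^{-3s/2}).$$
All these errors are holomorphic in $\psi$, so the estimates hold in $C^1$ on $\|\psi\|\le R$. On this ball $Dw=\tO(1)$. Hence the remainder in Lemma \ref{ret} satisfies $\rho_*^{-1}\mathcal R(\rho_*\psi)=\tO(N^{-1})$ in $C^1$. Consequently,
$$\rho_*^{-1}P(\rho_*\psi)-\big[p(\mu+2q)\cos x-\tfrac12p^2\cos2x\big]\to0\quad\text{in }C^1(\{\|\psi\|\le R\},Z).$$
In the variables $X=p/\sqrt\mu$ and $Y=-2q/\mu$, the limit map is
$$F(X,Y)=\big(\mu X(1-Y),\,X^2\big).$$

\underline{Step II: symbolic dynamics.} We argue as in the anti-integrable limit \cite{AA}. On the rectangle $\mathcal Q=\{|X|\le2,\ |Y-1|\le1/2\}$, the map $F$ has the two inverse branches
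$$\gamma_\pm(X,Y)=\Big(\pm\sqrt Y,\ 1\mp\frac X{\mu\sqrt Y}\Big).$$
For $\mu\ge10$, the branch $\gamma_\pm$ maps $\mathcal Q$ into its subset $\{0.7\le\pm X\le1.3,\ |Y-1|\le0.3\}$. In the maximum norm,
$$\|D\gamma_\pm\|\le\max\big(1/\sqrt2,\ 3\sqrt2/\mu\big)<1.$$
Let $K=\gamma_+(\mathcal Q)\cup\gamma_-(\mathcal Q)$. For each sequence $(\sigma_n)\in\{-1,1\}^{\mathbb Z}$, there is exactly one complete orbit in $K$ with $\operatorname{sign}X_n=\sigma_n$. Its $n$-th point is the limit of the compositions $\gamma_{\sigma_n}\circ\gamma_{\sigma_{n+1}}\circ\cdots$. So $\hat K$ is the full shift on two symbols.

Apply Lemma \ref{per} with $\xi=(X,Y)$, with $\eta$ the complementary component of $\psi$, and with $\Gamma=0$. Together with Lemma \ref{ret}, it gives the hyperbolic set and the conjugacy. Along its orbits $\eta_n=o(1)$. Therefore
$$u(\tau_n,0)-u(\tau_n,\pi)=2e^{-N/2}\rho_*\big(\sqrt\mu\,X_n+o(1)\big),$$
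and this has the sign $\sigma_n$. \qed

\end{document}
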